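\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
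\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Mean}{\mathrm{M}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator*{\EE}{\mathbb{E}}

\begin{document}

\title[Dense sets and polynomial equations]{Dense sets of integers and polynomial equations in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We look for solutions of Waring's equation $N=x_1^d+\dots+x_s^d$ for which a given set $\cA$ contains the pattern $n,\ n+p_1(x),\dots,n+p_r(x)$. Let $s$ be large. If the $p_i$ vanish at $0$ and have degree less than $d$, then every set of positive density admits such solutions for all large multiples $N$ of a modulus $q$, which depends on the set only through its density. For weakly mixing sets we obtain all large $N$, and the $p_i$ may have any degree. In higher dimension, dense subsets of $\ZZ^s$ contain $k$-term progressions whose difference solves the equation, for all large multiples $N$ of some $q$, precisely when $d\geq k$. The results for dense sets come from a Hardy--Littlewood formula for polynomial multiple correlations of nilpotent group actions.
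\end{abstract}

\maketitle

\section{Introduction}

The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL} finds the pattern $n,\ n+p_1(x),\dots,n+p_r(x)$ in any dense set of integers, provided that $p_i(0)=0$. Leibman \cite{Leibman} extended it to nilpotent groups. In the integers the exact hypothesis is known. Call $p_1,\dots,p_r\in\ZZ[x_1,\dots,x_s]$ \emph{jointly intersective} if they have a common zero modulo every positive integer.

\begin{theorem}[Bergelson, Leibman, Lesigne \cite{BLL}]\label{thm:BLL}
Let $p_1,\dots,p_r$ be jointly intersective, let $T$ be an invertible transformation preserving a probability measure $\mu$, and let $\mu(E)>0$. Then the mean value of $\mu(E\cap T^{p_1(x)}E\cap\dots\cap T^{p_r(x)}E)$ over $x\in\ZZ^s$ is positive.
\end{theorem}

In these results the parameter $x$ is free. We ask instead that it solve an equation $F(x)=N$, with $N$ given in advance. The solutions form a set of density zero, so mean values over $\ZZ^s$ say nothing about an individual $N$.

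For linear $F$, the problem was considered by Konieczny for weakly mixing sets, a class of pseudorandom sets studied earlier by Fish \cite{Fish}. Related ergodic averages appear in the work of Kifer \cite{Kifer}.

\begin{theorem}[Konieczny \cite{Konieczny}]\label{thm:Kon}
Let $\cA\subset\NN$ be weakly mixing and let $p\in\ZZ[x]$ have odd degree. For each large $N$, the equation $x_1+x_2=N$ has a solution in $\NN^2$ such that $n,\ n+p(x_1),\ n+p(x_2)\in\cA$ for some $n$.
\end{theorem}

For non-linear $F$ and arbitrary dense sets, the model result concerns patterns with two points. It is the discrete form of the Euclidean theorem on large distances, for which see \cite{Bourgain}. The underlying averages of one function were studied for forms of any degree in \cite{Magyar02}.

\begin{theorem}[Magyar \cite{Magyar08}]\label{thm:Magyar}
Given $s\geq5$ and $\delta>0$, there is $q$ with the following property. If $\cA\subset\ZZ^s$ has upper density at least $\delta$, then every large multiple of $q$ equals $x_1^2+\dots+x_s^2$ for some $x\in\cA-\cA$.
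\end{theorem}

In $\RR^s$, progressions of length three with every large $\ell^p$ gap were found by Cook, Magyar and Pramanik \cite{CMP}. Corners were treated in \cite{DKR}, and longer progressions by Durcik and Kova\v{c} \cite{DK}. In the integers one is led to the following problem.

\begin{question}\label{q:main}
Does the polynomial Szemer\'edi theorem survive the constraint $F(x)=N$, for every large $N$ subject to a congruence condition? What changes if the set is weakly mixing?
\end{question}

We answer this for forms in many variables. The combinatorial results are stated for
\[
F_d(x)=x_1^d+\dots+x_s^d,\qquad d\geq2 .
\]
Given $p_1,\dots,p_r$ and $\cA$, let $\cR(\cA)$ be the set of values $F_d(x)$, where $x\in\NN^s$ is such that $n,\ n+p_1(x),\dots,n+p_r(x)\in\cA$ for some $n$. We put $p_0=0$. The family $(p_i)$ is \emph{$F$-admissible} if, for all $0\leq i<j\leq r$, the difference $p_i-p_j$ is non-constant and its homogeneous part of top degree is not divisible by $F$.

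\begin{theorem}\label{thm:main}
For all $r,D,d$ there is $s_0$ such that the following holds for $s\geq s_0$ and $p_1,\dots,p_r\in\ZZ[x_1,\dots,x_s]$ of degree at most $D$.
\begin{enumerate}
\item[(a)] Let $D<d$. Then $\cR(\cA)$ contains an infinite arithmetic progression for every $\cA\subset\ZZ$ of positive upper Banach density if and only if the $p_i$ are jointly intersective.
\item[(b)] Let $D<d$ and $p_i(0)=0$ for all $i$. For each $\delta>0$ there is $q$ such that $\cR(\cA)$ contains all large multiples of $q$ whenever $\cA$ has upper Banach density at least $\delta$.
\item[(c)] Let $D$ be arbitrary. If $(p_i)$ is $F_d$-admissible and $\cA$ is weakly mixing, then $\cR(\cA)$ contains all large integers.
\end{enumerate}
\end{theorem}

Parts (a) and (b) are false for $D=d$, as we show in Section \ref{sec:End}. Part (c) is the analogue of Theorem \ref{thm:Kon} for Waring's equation. In the next result the number of variables does not depend on the dimension $m$ of the set. Thus $m=s$ is allowed, as in Theorem \ref{thm:Magyar}.

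\begin{theorem}\label{thm:multi}
For all $r,D$ there is $t(r,D)$, with $t(r,1)=r+1$, such that the following holds. Let $d\geq t(r,D)$ and $s>(d-1)2^{d+1}$. Let $p_1,\dots,p_r\colon\ZZ^s\to\ZZ^m$ be polynomial maps with integer coefficients, of degree at most $D$, with $p_i(0)=0$. For each $\delta>0$ there is $q$ such that $\cR(\cA)$ contains all large multiples of $q$ whenever $\cA\subset\ZZ^m$ has upper Banach density at least $\delta$.
\end{theorem}

In particular, if $d\geq k$ and $s>(d-1)2^{d+1}$, then a dense subset of $\ZZ^s$ contains progressions $n,\ n+x,\dots,n+(k-1)x$ with $F_d(x)$ equal to any large multiple of $q$. This fails for every $d<k$.

Both theorems are deduced from statements in ergodic theory, for which we need some terminology. The \emph{rank} $\rk F$ of a form $F\in\ZZ[x_1,\dots,x_s]$ is the codimension in $\CC^s$ of the set where $\nabla F=0$. For example, $\rk F_d=s$. Fix $\kappa\geq1$ and polynomials $p_{ij}\in\ZZ[x_1,\dots,x_s]$ of degree at most $D$, for $i\in[r]$ and $j\in[m]$. A \emph{correlation} is a function on $\ZZ^s$ of the form
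\begin{equation}\label{eq:corr}
a(x)=\int f_0\cdot\prod_{i=1}^r g_i(x)f_i\,d\mu,\qquad g_i(x)=T_1^{p_{i1}(x)}\cdots T_m^{p_{im}(x)} .
\end{equation}
Here $\abs{f_i}\leq1$, and $T_1,\dots,T_m$ are invertible transformations which preserve a probability measure $\mu$ and generate a nilpotent group of class at most $\kappa$. Writing $\Mean$ for the mean value over $\ZZ^s$, we define the local densities
\[
\sigma_W(a,N)=W\cdot\Mean\big(a\cdot1_{\{F\equiv N \bmod W\}}\big).
\]
Once a basis of $\ZZ^s$ is fixed, a \emph{box} is a parallelepiped in $\RR^s$ with edges parallel to the basis vectors. The usual singular integral of $F$ over a box $\fB$ is denoted by $\fJ$.

\begin{theorem}\label{thm:HL}
Let $F$ be a form of degree $d\geq2$. There are constants $R(rm,d)$ and $t(r,D,\kappa)$ for which each of the conditions
\begin{enumerate}
\item[(i)] $d>D$ and $\rk F\geq R(rm,d)$,
\item[(ii)] $d\geq t(r,D,\kappa)$ and $\rk F>(d-1)2^{d+1}$,
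\item[(iii)] $\kappa=D=1$, $d\geq r+1$ and $\rk F>(d-1)2^{d+1}$
\end{enumerate}
implies the following. The limit $\fS(a,N)=\lim_{Q\to\infty}\sigma_{Q!}(a,N)$ exists, uniformly in $N\in\ZZ$ and in the correlation $a$. Moreover, for a suitable basis of $\ZZ^s$, every box $\fB$ and every correlation $a$,
\begin{equation}\label{eq:HL}
\sum_{x\in P\fB,\ F(x)=N}a(x)=P^{s-d}\Big(\fS(a,N)\,\fJ(N/P^d)+o(1)\Big)
\end{equation}
as $P\to\infty$, uniformly in $N$. In cases (ii) and (iii) any basis will do.
\end{theorem}

For $a=1$ this is Birch's formula \cite{Birch}. The next result shows that the main term is positive in the case needed for recurrence.

\begin{theorem}\label{thm:positive}
In the setting of Theorem \ref{thm:HL}, assume that $p_{ij}(0)=0$ for all $i,j$ and that $\fS(1,0)>0$. For each $\delta>0$ there are $q\in\NN$ and $\eta>0$ such that $\fS(a,N)\geq\eta$ whenever $q\mid N$ and $a$ is a correlation with $f_0=\dots=f_r=1_E$, $\mu(E)\geq\delta$.
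\end{theorem}

Under weak mixing, no relation between $d$ and $D$ is needed.

\begin{theorem}\label{thm:WM}
Let $F$ be a form of degree $d\geq2$ whose rank is large in terms of $r,D,d$. Let $(p_i)_{i=1}^r$ be an $F$-admissible family of degree at most $D$. If $T$ is invertible and weakly mixing and $f_i\in L^\infty(\mu)$, then
\[
\sum_{x\in[-P,P]^s,\ F(x)=N}\ \abs{\int\prod_{i=0}^rT^{p_i(x)}f_i\,d\mu-\prod_{i=0}^r\int f_i\,d\mu}=o(P^{s-d})
\]
as $P\to\infty$, uniformly in $N$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:multi} assuming \ref{thm:HL}, \ref{thm:positive} and \ref{thm:WM}]
Take $F=F_d$ and $P=N^{1/d}$. Choose a box $\fB\subset(0,\infty)^s$ whose interior contains a point where $F=1$. By Fact \ref{fact:classical} below, $\fJ(1)>0$ and $\inf_N\fS(1,N)>0$.

Let $\cA\subset\ZZ^m$ have upper Banach density $\delta>0$. Furstenberg's correspondence principle gives a $\ZZ^m$-action and a set $E$ with $\mu(E)=\delta$ such that the pattern with parameter $x$ occurs in $\cA$ whenever
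\[
a(x):=\mu\big(E\cap T^{p_1(x)}E\cap\dots\cap T^{p_r(x)}E\big)>0 .
\]
Theorem \ref{thm:main}(b) now follows from Theorem \ref{thm:positive} and case (i) of Theorem \ref{thm:HL}. Theorem \ref{thm:multi} follows likewise from cases (ii) and (iii).

In Theorem \ref{thm:main}(a), the sets $\cA=k\ZZ$ show that intersectivity is necessary. Conversely, it gives $\Mean(a)>0$ by Theorem \ref{thm:BLL}. The average of $\sigma_W(a,N)$ over $N \bmod W$ equals $\Mean(a)$. Taking $W=Q!$ with $Q$ large, we find a residue class on which $\fS(a,N)\geq\Mean(a)/2$. By \eqref{eq:HL}, all its large elements lie in $\cR(\cA)$.

In Theorem \ref{thm:main}(c) the system can be taken weakly mixing. The equation $F_d(x)=N$ has $\gg P^{s-d}$ solutions in $\NN^s$. By Theorem \ref{thm:WM}, only $o(P^{s-d})$ of them have $a(x)=0$.
\end{proof}

\begin{remark}
Our answer to Question \ref{q:main} is incomplete in one important respect: for a given degree, we cannot treat all patterns with a fixed number of variables. In particular, we prove nothing about sums of three or four squares.
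\end{remark}

Section \ref{sec:Def} collects notation and quoted results. In Section \ref{sec:Circle} we reduce Theorem \ref{thm:HL} to a minor arc estimate and prove Theorem \ref{thm:positive}. The estimate is proved in Section \ref{sec:PET} in cases (ii) and (iii), and in Section \ref{sec:Reg} in case (i). Theorem \ref{thm:WM} is proved in Section \ref{sec:WM}. Section \ref{sec:End} contains the counterexamples.

Several of the ideas below are borrowed. Controlling a weighted ergodic average by a Gowers norm of the weight is as in \cite{FHK}, and the oscillatory part of a surface measure is treated in this way in \cite{CMP,DKR,DK}. Our PET induction \cite{Bergelson} uses Walsh's reduction \cite{Walsh}. The analytic estimates are those of Birch \cite{Birch} and Schmidt \cite{Schmidt}. Regularising a system of forms and then taking a second moment follows Cook and Magyar \cite{CM}. The proof of Theorem \ref{thm:positive} combines uniform recurrence, as in \cite{BHMP}, with the averaging argument of Varnavides \cite{Varnavides}.

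\section{Definitions and background}\label{sec:Def}

We write $[n]=\{1,\dots,n\}$, $\TT=\RR/\ZZ$ and $e(\alpha)=e^{2\pi i\alpha}$, and $\norm{\alpha}$ is the distance from $\alpha$ to $\ZZ$. Averages over finite sets are denoted by $\EE$. Sums over subsets of $\RR^s$ run over their integer points. Implied constants may depend on $F$, on $\fB$ and on the polynomials, but not on $P$, $Q$, $N$ or the correlation. A transformation acts on functions by $Tf=f\circ T^{-1}$, so that $T1_E=1_{TE}$ and groups act on the left.

A set $\cA\subset\NN$ of positive upper density is \emph{weakly mixing} if its indicator sequence is generic for a weakly mixing shift-invariant measure. Passing to the invertible extension, we obtain a weakly mixing $T$ and a set $E$ of positive measure such that $\{n: n+n_0,\dots,n+n_r\in\cA\}$ has density $\mu(T^{n_0}E\cap\dots\cap T^{n_r}E)$ for all $n_i\in\ZZ$.

We use three results from ergodic theory.

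\begin{fact}[Walsh \cite{Walsh}; see also \cite{ZK}]\label{fact:Walsh}
The averages of a correlation along any F\o lner sequence in $\ZZ^s$ converge, and the limit does not depend on the sequence.
\end{fact}

The restriction of a correlation to a residue class is again a correlation, for other polynomials. Hence Fact \ref{fact:Walsh} also applies to a correlation multiplied by a periodic function, and $\sigma_W(a,N)$ is well defined.

\begin{fact}[Leibman \cite{Leibman}]\label{fact:Leibman}
If $s=1$, all $p_{ij}(0)=0$, and $f_0=\dots=f_r=1_E$ with $\mu(E)>0$, then the correlation \eqref{eq:corr} is positive at some $x\in\NN$.
\end{fact}

\begin{fact}[{Konieczny \cite[Theorem 3.2]{Konieczny}}]\label{fact:uniform}
Let $q_0^{(t)}=0$ and $q_1^{(t)},\dots,q_r^{(t)}\in\ZZ[u]$, where $t$ runs over any index set. Suppose that for $i\neq j$ the polynomial $q_i^{(t)}-q_j^{(t)}$ is non-constant, with degree and leading coefficient independent of $t$. If $T$ is invertible and weakly mixing and $f_i\in L^\infty(\mu)$, then as $U\to\infty$,
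\[
\EE_{u\in[U]}\prod_{i=1}^rT^{q_i^{(t)}(u)}f_i\longrightarrow\prod_{i=1}^r\int f_i\,d\mu\quad\text{in }L^2,\text{ uniformly in }t.
\]
\end{fact}

Put
\[
I(\beta)=\int_{\fB}e(\beta F(\xi))\,d\xi,\qquad \fJ_Q(\tau)=\int_{-Q}^QI(\beta)e(-\beta\tau)\,d\beta .
\]

\begin{fact}[\cite{Birch}, \cite{Davenport}]\label{fact:classical}
Let $\rk F>(d-1)2^d$. As $Q\to\infty$, the functions $\sigma_{Q!}(1,\cdot)$ and $\fJ_Q$ converge uniformly to bounded functions $\fS(1,\cdot)$ and $\fJ$. We have $\fJ(\tau)>0$ if $F$ takes the value $\tau\neq0$ in the interior of $\fB$. For $F=F_d$ we have $\inf_{N\in\ZZ}\fS(1,N)>0$.
\end{fact}

The \emph{Schmidt rank} of a rational form of degree at least $2$ is the least $h$ for which it can be written as $\sum_{i=1}^hA_iB_i$, with $A_i,B_i$ rational forms of positive degree. The gradient of such a sum vanishes where all $A_i$ and $B_i$ do, so $F$ has Schmidt rank at least $\frac12\rk F$.

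\begin{fact}[Schmidt \cite{Schmidt}]\label{fact:Schmidt}
There is a function $H_0(n,D)$, non-decreasing in both arguments, with the following property. Let $G_1,\dots,G_n$ be integer forms in $s$ variables, of degrees $2\leq e_j\leq D$. Suppose that every non-trivial rational linear combination of forms $G_j$ of one degree has Schmidt rank at least $H_0(n,D)$. Let $\mathfrak N(Q)$ be the set of $\beta\in\TT^n$ for which some positive integer $q\leq Q$ satisfies $\norm{q\beta_j}\leq QP^{-e_j}$ for all $j$. Then, for any box $\fB$,
\[
\lim_{Q\to\infty}\limsup_{P\to\infty}P^{e_1+\dots+e_n-s}\int_{\TT^n\setminus\mathfrak N(Q)}\Big|\sum_{x\in P\fB}e\Big(\sum_j\beta_jG_j(x)\Big)\Big|\,d\beta=0 .
\]
\end{fact}

This is the analytic content of the proof of \cite[Theorem II]{Schmidt}: the minor arc estimate, the major arc approximation, and the absolute convergence of the singular series and integral. See also \cite{BHB}. Since $\mathfrak N(Q)$ has measure $O_Q(P^{-\sum e_j})$, the same integral over all of $\TT^n$ is $O(P^{s-\sum e_j})$.

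\section{The circle method for correlations}\label{sec:Circle}

For a correlation $a$, let
\[
S_a(\alpha)=\sum_{x\in P\fB}a(x)e(\alpha F(x)).
\]
The left side of \eqref{eq:HL} equals $\int_\TT S_a(\alpha)e(-\alpha N)\,d\alpha$. Let $\fM(Q)$ be the set of $\alpha\in\TT$ such that $\norm{q\alpha}\leq QP^{-d}$ for some positive integer $q\leq Q$.

Fact \ref{fact:Walsh} comes with no rate of convergence, so we can evaluate $S_a$ on $\fM(Q)$ only when $Q$ is fixed. The remaining arcs must therefore be estimated without losing even a logarithm of $P$.

\begin{proposition}\label{prop:minor}
Assume (i), (ii) or (iii). For a suitable basis, arbitrary in cases (ii) and (iii), and for any box, there is a function $\e(Q)\to0$ such that for every correlation $a$,
\[
\limsup_{P\to\infty}\ \sup_{N,\fm}\ P^{d-s}\abs{\int_{\fm}S_a(\alpha)e(-\alpha N)\,d\alpha}\leq\e(Q).
\]
Here $\fm$ ranges over the measurable subsets of $\TT\setminus\fM(Q)$.
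\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:HL} assuming Proposition \ref{prop:minor}]
Fix $Q\in\NN$ and put $W=Q!$. The arcs $\{b/W+\beta P^{-d}:\abs\beta\leq Q\}$, for $b\bmod W$, cover $\fM(Q)$ and are disjoint for large $P$. Cut $\fB$ into small boxes. The dilates of each form a F\o lner sequence, and on each of them $e(\beta F(x/P))$ is nearly constant. Fact \ref{fact:Walsh} therefore gives
\[
P^{-s}S_a(b/W+\beta P^{-d})\longrightarrow\Mean\big(a\cdot e(bF/W)\big)\,I(\beta),
\]
uniformly for $\abs\beta\leq Q$. Integrate over these arcs, sum over $b$, and apply Proposition \ref{prop:minor} to the rest of $\TT$. We obtain
\begin{equation}\label{eq:approx}
\limsup_{P\to\infty}\ \sup_N\ \Big|P^{d-s}\sum_{x\in P\fB,\ F(x)=N}a(x)-\sigma_{Q!}(a,N)\fJ_Q(N/P^d)\Big|\leq\e(Q).
\end{equation}
Since $\abs{\sigma_{Q!}(a,N)}\leq\sigma_{Q!}(1,N)\ll1$, we may replace $\fJ_Q$ by $\fJ$ after enlarging $\e(Q)$. It still tends to $0$ and does not depend on $a$.

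Pick $\tau$ with $\fJ(\tau)>0$. Given $Q\leq Q'$ and $N_0$, apply \eqref{eq:approx} for both $Q$ and $Q'$, with $N\equiv N_0\bmod Q'!$ and $N/P^d\to\tau$. As $\fJ$ is continuous, this yields
\[
\abs{\sigma_{Q!}(a,N_0)-\sigma_{Q'!}(a,N_0)}\leq\frac{\e(Q)+\e(Q')}{\fJ(\tau)} .
\]
Thus $\sigma_{Q!}(a,N)$ converges uniformly in $a$ and $N$. Letting $Q\to\infty$ in \eqref{eq:approx} gives \eqref{eq:HL}.
\end{proof}

A positive mean value of $a$ does not by itself make $\fS(a,0)$ positive, because $a$ might avoid the set $\{F\equiv0\bmod W\}$. We rule this out by using the fact that the set is a cone.

\begin{lemma}\label{lem:dilate}
Suppose that $p_{ij}(0)=0$ for all $i,j$, and let $\delta>0$. There is $L\in\NN$ such that every correlation with $f_0=\dots=f_r=1_E$ and $\mu(E)\geq\delta$ satisfies
\[
\max_{l\in[L]}a(lx)\geq1/L\qquad\text{for all }x\in\ZZ^s .
\]
\end{lemma}

\begin{proof}
Let $\Gamma$ be the free nilpotent group of class $\kappa$ on generators $S_{ijk}$, for $i\in[r]$, $j\in[m]$, $k\in[D]$. Put $\gamma_0(l)=1$ and $\gamma_i(l)=\prod_j\prod_kS_{ijk}^{l^k}$.

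Let $C\subset\{0,1\}^\Gamma$ be the set of points whose coordinate at the identity is $1$. The invariant probability measures $\nu$ with $\nu(C)\geq\delta$ form a compact set. By Fact \ref{fact:Leibman}, it is covered by the increasing open sets
\[
\Big\{\nu:\ \max_{l\in[L]}\nu\Big(\bigcap_{i=0}^r\gamma_i(l)C\Big)>1/L\Big\},\qquad L\in\NN .
\]
Hence one of them covers it. Coding orbits by their visits to $E$, we get the same inequality for every $\Gamma$-action and every $E$ with $\mu(E)\geq\delta$.

Now fix $x$, and let $p_{ijk}$ be the homogeneous part of $p_{ij}$ of degree $k$. Let $S_{ijk}$ act as $T_j^{p_{ijk}(x)}$. Then $\gamma_i(l)$ acts as $g_i(lx)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
If $x\in[P]^s$ and $W\mid F(x)$, then $lx\in[LP]^s$ and $W\mid F(lx)$ for all $l\in[L]$. Each point has at most $L$ representations as $lx$. By Lemma \ref{lem:dilate},
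\[
L\sum_{x\in[LP]^s,\ W\mid F(x)}a(x)\geq\frac1L\,\#\{x\in[P]^s:W\mid F(x)\}.
\]
Thus $\sigma_W(a,0)\geq L^{-s-2}\sigma_W(1,0)$ for every $W$. Put $\eta=\frac12L^{-s-2}\fS(1,0)$, so that $\fS(a,0)\geq2\eta$. Choose $Q$ such that $\abs{\fS(a,N)-\sigma_{Q!}(a,N)}\leq\eta/2$ for all $a$ and $N$, and let $q=Q!$. If $q\mid N$, then $\sigma_q(a,N)=\sigma_q(a,0)$, and hence $\fS(a,N)\geq\eta$.
\end{proof}

\section{PET induction}\label{sec:PET}

Each use of the Cauchy--Schwarz inequality removes one function from a correlation and differentiates the phase $\alpha F$ once. If the functions run out early enough, what remains is the expression produced by Weyl differencing. We now make this precise.

Let $G$ be the acting group. A \emph{family} is a finite set $\cG$ of maps $g\colon\ZZ^s\to G$ with $g(0)=1$. The normalisation costs nothing, since $g(x)f=g(x)g(0)^{-1}\big(g(0)f\big)$. Functions attached to the same map can be multiplied together. Thus \eqref{eq:corr} is attached to a family with at most $r+1$ members.

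\begin{definition}
Let $g\in\cG$ and $h\in\ZZ^s$. For $g'\in\cG\setminus\{g\}$, write $u=g^{-1}g'$ and define the \emph{twin} of $g'$ by
\[
g'_h(x)=g(x)\,u(x+h)\,u(h)^{-1}.
\]
The \emph{reduction} of $\cG$ with pivot $g$ and shift $h$ consists of all $g'\in\cG\setminus\{g\}$ and their twins. The empty family has \emph{order} at most $t$ for every $t\geq0$. A non-empty family has order at most $t+1$ if, for some pivot, all its reductions have order at most $t$.
\end{definition}

By induction, order at most $t$ implies order at most $t+1$. For finitely supported $w\colon\ZZ^s\to\CC$, put $\Delta_hw(x)=w(x)\overline{w(x+h)}$ and
\[
V_t(w)=\sum_{h_1,\dots,h_{t-1}\in\ZZ^s}\Big|\sum_x\Delta_{h_1}\cdots\Delta_{h_{t-1}}w(x)\Big|^2 .
\]

\begin{lemma}\label{lem:CS}
Let $\cG$ have order at most $t\geq1$, let $\abs{f_g}\leq1$ for $g\in\cG$, and let $w$ be supported in $P\fB$. Then
\[
\Big|\sum_xw(x)\int\prod_{g\in\cG}g(x)f_g\,d\mu\Big|^{2^t}\ll P^{s(2^t-t-1)}V_t(w),
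\]
with an implied constant depending only on $\fB$ and $t$.
\end{lemma}

\begin{proof}
Denote the sum by $\Lambda$. If $t=1$, then $\cG$ has at most one member, the integral does not depend on $x$, and $\abs\Lambda^2\leq V_1(w)$.

Suppose that the lemma holds for $t$. Let $\cG$ have order at most $t+1$, with pivot $g$. (If $\cG$ is empty, adjoin the constant map with the function $1$.) Write $u_{g'}=g^{-1}g'$. Since $\mu$ is invariant,
\[
\Lambda=\int f_g\cdot\sum_xw(x)\prod_{g'\neq g}u_{g'}(x)f_{g'}\,d\mu .
\]
Apply Cauchy--Schwarz, expand the square, and act by $g(x)$ inside the integral. This gives $\abs\Lambda^2\leq\sum_h\Lambda_h$, where
\[
\Lambda_h=\sum_x\Delta_hw(x)\int\prod_{g'\neq g}g'(x)f_{g'}\cdot g'_h(x)\big(u_{g'}(h)\overline{f_{g'}}\big)\,d\mu .
\]
Each $\Lambda_h$ is a sum of the same kind for a reduction of $\cG$, and only $O(P^s)$ shifts $h$ contribute. H\"older's inequality and the inductive hypothesis give
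\[
\abs\Lambda^{2^{t+1}}\ll P^{s(2^t-1)}\sum_hP^{s(2^t-t-1)}V_t(\Delta_hw)=P^{s(2^{t+1}-t-2)}V_{t+1}(w).\qedhere
\]
\end{proof}

The bound on the order must not depend on $s$ or $m$, since both are chosen after $d$.

\begin{lemma}\label{lem:order}
Every correlation \eqref{eq:corr} is attached to a family of order at most $t(r,D,\kappa)$, for some constant depending only on $r,D,\kappa$. One can take $t(r,1,1)=r+1$.
\end{lemma}

\begin{proof}
If $\kappa=D=1$, the normalised maps are homomorphisms into an abelian group. Then $g'_h=g'$, so each reduction removes one member and adds none.

In general we may take $G$ to be free nilpotent of class $\kappa$ on $T_1,\dots,T_m$. By Magnus' theorem \cite[Chapter 5]{MKS}, the map $T_j\mapsto1+Y_j$ embeds $G$ in the algebra of polynomials in non-commuting variables $Y_j$, truncated above degree $\kappa$. For $l\geq0$, let $\cU_l$ consist of the maps $u=1+u_1+\dots+u_\kappa$ from $\ZZ^s$ to this algebra, where $u_i$ is homogeneous of degree $i$ in $Y$ and is a polynomial of degree at most $Di-l$ in $x$. A polynomial of negative degree is zero.

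The $\cU_l$ form a decreasing sequence of groups, our maps lie in $\cU_0$, and $\cU_{D\kappa+1}=\{1\}$. Suppose that $u\in\cU_l$ and $u(0)=1$. Then
\[
u(x)^{-1}u(x+h)=1+u(x)^{-1}\big(u(x+h)-u(x)\big)\in\cU_{l+1}.
\]
Also $u_i=0$ whenever $Di-l\leq0$, so the constant map $u(h)$ lies in $\cU_{l+1}$. Hence, in a reduction with pivot $g$,
\begin{equation}\label{eq:twin}
g'\in g\,\cU_l\quad\Longrightarrow\quad g'_h\in g'\,\cU_{l+1}.
\end{equation}
Applying this with the largest possible $l$, we see that for every $j$, the twin $g'_h$ lies in $g\,\cU_j$ if and only if $g'$ does.

We claim the following, by downward induction on $l$. If a family has at most $n$ members and $C$ is a left coset of $\cU_l$, then all members in $C$ can be removed by reductions with pivots in $C$. The number of reductions is bounded in terms of $n,l,D,\kappa$, whatever the shifts.

For $l=D\kappa+1$ the coset is a single map, and one reduction suffices. For smaller $l$, the members in $C$ occupy at most $n$ cosets $C_1,C_2,\dots$ of $\cU_{l+1}$. We clear these in turn by the inductive hypothesis. By \eqref{eq:twin}, the twin of a member of $C_i$ stays in $C_i$, and the twin of a map outside $C$ stays outside $C$. So no new coset in $C$ becomes occupied, and a cleared coset remains empty. Each reduction at most doubles the size of the family, so the total number of steps is bounded as claimed.

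The case $l=0$, $n=r+1$ proves the lemma.
\end{proof}

The last ingredient is Birch's form of Weyl's inequality. The square in the definition of $V_d$ removes the usual logarithms. A proof is given in the appendix.

\begin{lemma}\label{lem:Weyl}
Let $w(x)=1_{P\fB}(x)e(\alpha F(x))$. If $1\leq Q\leq P^{d-1}$ and $\alpha\notin\fM(Q)$, then $V_d(w)\ll P^{(d+1)s}Q^{-\rk F/(d-1)}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:minor}, cases (ii) and (iii)]
By Lemma \ref{lem:order}, the family has order at most $d$. For $1\leq Q\leq P^{d-1}$ and $\alpha\notin\fM(Q)$, Lemmas \ref{lem:CS} and \ref{lem:Weyl} give
\[
\abs{S_a(\alpha)}\ll P^sQ^{-K},\qquad K=\frac{\rk F}{(d-1)2^d}>2 .
\]
The set $\fM(Q)$ has measure $O(Q^2P^{-d})$. By Dirichlet's theorem it is all of $\TT$ once $Q\geq P^{d/2}$, and $P^{d/2}\leq P^{d-1}$. Summing over the sets $\fM(2^{j+1}Q)\setminus\fM(2^jQ)$, we get
\[
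\int_{\TT\setminus\fM(Q)}\abs{S_a(\alpha)}\,d\alpha\ll P^{s-d}\sum_{j\geq0}(2^jQ)^{2-K}\ll P^{s-d}Q^{2-K}.\qedhere
\]
\end{proof}

\section{Regular systems of forms}\label{sec:Reg}

If $d$ is smaller than the order of the family, differencing destroys the phase before the functions are removed. We then use a different feature of a correlation: it depends on $x$ only through boundedly many polynomials.

Put $H(n)=H_0(n+2,\max(D,d))+n$. A list $R=(R_1,\dots,R_n)$ of integer forms, of degrees $1\leq e_j\leq D$, is \emph{regular} if the following conditions hold.
\begin{enumerate}
\item The linear forms in the list are linearly independent.
\item Every non-trivial rational linear combination of forms among $R_1,\dots,R_n,F$, all of one degree at least $2$, has Schmidt rank at least $H(n)$.
\end{enumerate}
We grade $\QQ[y_1,\dots,y_n,z]$ by giving $y_j$ weight $e_j$ and $z$ weight $d$.

\begin{lemma}\label{lem:reg}
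Suppose that at most $n_0$ rational forms of degrees between $1$ and $D$ are given, and that $\rk F$ is large in terms of $n_0,D,d$. Then there is a regular list $R$ such that each given form of degree $k$ equals $\pi(R(x),F(x))$ for some $\pi\in\QQ[y,z]$ which is homogeneous of weight $k$.
\end{lemma}

\begin{proof}
Start with the given forms. If condition (1) fails, discard a redundant linear form. If condition (2) fails for a combination involving some $R_j$, write that combination as $\sum_{i\leq h}A_iB_i$ with $h<H(n)$, and replace $R_j$ by the forms $A_i$ and $B_i$. In either case the given forms remain in the graded algebra generated by $F$ and the list.

Each step removes one form and adds fewer than $2H(n)$ forms of smaller degree. So the vector which counts the forms of each degree decreases in the reverse lexicographic order, and it has finitely many possible successors. By K\H{o}nig's lemma, only finitely many vectors can arise. Hence $n$ stays bounded in terms of $n_0,D,d$.

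If $\rk F\geq2H(n)$ for all these $n$, then condition (2) cannot fail for a multiple of $F$ alone. The process therefore ends with a regular list, once denominators are cleared.
\end{proof}

Let $R$ be regular, with $n_1$ linear forms. Choose a basis of $\ZZ^s$ in which these depend only on the first $n_1$ coordinates, and replace them by those coordinates. We write $x=(u,v)$ with $u\in\ZZ^{n_1}$, and take boxes with respect to this basis. Put $\mathcal D=e_1+\dots+e_n$. For a measurable set $\fm\subset\TT$ and $y\in\ZZ^n$, let
\[
\rho_{\fm}(y)=\sum_{x\in P\fB,\ R(x)=y}\ \int_{\fm}e\big(\alpha(F(x)-N)\big)\,d\alpha .
\]
Thus $\rho_\TT(y)$ counts the $x\in P\fB$ with $R(x)=y$ and $F(x)=N$. All these functions are supported on a set $Y_P=\{y:\abs{y_j}\leq CP^{e_j}\}$, which has $\asymp P^{\mathcal D}$ elements.

\begin{lemma}\label{lem:L2}
We have $\sum_y\rho_\TT(y)^2\ll P^{2s-2d-\mathcal D}$, uniformly in $N$. Moreover,
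\[
\lim_{Q\to\infty}\limsup_{P\to\infty}\ \sup_{N,\ \fm\subset\TT\setminus\fM(Q)}P^{2d+\mathcal D-2s}\sum_y\abs{\rho_\fm(y)}^2=0 .
\]
\end{lemma}

\begin{proof}
In the $2s-n_1$ variables $(u,v,v')$, consider the forms
\[
F(u,v),\qquad F(u,v'),\qquad R_j(u,v)-R_j(u,v')\quad(e_j\geq2).
\]
Their degrees add up to $2d+\mathcal D-n_1$. A non-trivial combination of those of one degree has the shape $G(u,v)+G'(u,v')$, where at least one of $G,G'$ is a non-trivial combination of $F$ and the $R_j$. Suppose that it is $G$. Setting $u=0$ and $v'=0$ does not increase Schmidt rank, and it leaves $G(0,v)$. This form has Schmidt rank at least $H(n)-n_1$, because $G(u,v)-G(0,v)$ lies in the ideal generated by the $n_1$ coordinates of $u$. Hence Fact \ref{fact:Schmidt} applies to the system.

Let $S(\alpha,\alpha',\beta)$ be the exponential sum of this system over the box where $(u,v)$ and $(u,v')$ both lie in $P\fB$. Expand the square and detect the equations $R_j(u,v)=R_j(u,v')$ by integration. We get
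\[
\sum_y\abs{\rho_\fm(y)}^2\leq\int_\fm\int_\fm\int_{\TT^{n-n_1}}\abs{S(\alpha,-\alpha',\beta)}\,d\beta\,d\alpha'\,d\alpha .
\]
If $\alpha\notin\fM(Q)$, then $(\alpha,-\alpha',\beta)\notin\mathfrak N(Q)$. Both claims now follow from Fact \ref{fact:Schmidt} and the comment after it, since $(2s-n_1)-(2d+\mathcal D-n_1)=2s-2d-\mathcal D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}, case (i)]
Apply Lemma \ref{lem:reg} to the non-constant homogeneous parts of the $p_{ij}$. There are at most $rmD<rmd$ of them. Since $D<d$, the variable $z$ does not occur in the resulting expressions. Therefore $a(x)$ depends only on $R(x)$, and
\[
\abs{\int_\fm S_a(\alpha)e(-\alpha N)\,d\alpha}\leq\sum_{y\in Y_P}\abs{\rho_\fm(y)}\ll P^{\mathcal D/2}\Big(\sum_y\abs{\rho_\fm(y)}^2\Big)^{1/2}.
\]
The right side does not depend on $a$, and Lemma \ref{lem:L2} bounds it as required.
\end{proof}

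This completes the proofs of Theorems \ref{thm:HL} and \ref{thm:positive}.

\section{Weakly mixing systems}\label{sec:WM}

When $D\geq d$, the expressions given by Lemma \ref{lem:reg} may involve $F$. On the set $\{F=N\}$ they become polynomials in $y$ whose coefficients depend on $N$. We shall move $y$ along curves on which the leading terms are independent of $N$, so that Fact \ref{fact:uniform} applies.

\begin{proof}[Proof of Theorem \ref{thm:WM}]
We may assume that $\abs{f_i}\leq1$. In each positive degree, choose a basis for the span of the homogeneous parts of the $p_i$. Apply Lemma \ref{lem:reg} to these bases, and extend the resulting expressions linearly. This gives $\pi_0=0$ and $\pi_1,\dots,\pi_r\in\QQ[y,z]$ with
\[
p_i(x)=\pi_i(R(x),F(x)).
\]
For $i\neq j$, the highest weight in $\pi_i-\pi_j$ is $d_{ij}=\deg(p_i-p_j)$. If $\Pi_{ij}$ is the part of that weight, then $\Pi_{ij}(R,F)$ is the top homogeneous part of $p_i-p_j$. By admissibility, $\Pi_{ij}(y,0)$ is not the zero polynomial.

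Let $B$ be a common denominator for the coefficients of all the $\pi_i$. Choose $b\in B\ZZ^n$ with $\Pi_{ij}(b,0)\neq0$ for all $i\neq j$, and put
\[
\gamma(u)=(b_1u^{e_1},\dots,b_nu^{e_n}),\qquad u\in\ZZ .
\]
Call $(y,N)\in\ZZ^{n+1}$ \emph{integral} if every $\pi_i(y,N)$ is an integer. For such a pair, the polynomials
\[
q_i^{(y,N)}(u)=\pi_i(y+\gamma(u),N)
\]
lie in $\ZZ[u]$. Under this substitution, a monomial of weight $k$ in which $z$ has exponent $c$ becomes a polynomial of degree at most $k-cd$ in $u$. So the leading term of $q_i^{(y,N)}-q_j^{(y,N)}$ is $\Pi_{ij}(b,0)u^{d_{ij}}$, whatever $y$ and $N$ are. Thus Fact \ref{fact:uniform} applies, with the integral pairs as the index set.

For integral $(y,N)$ define
\[
\Phi(y,N)=\int\prod_{i=0}^rT^{\pi_i(y,N)}f_i\,d\mu-\prod_{i=0}^r\int f_i\,d\mu ,
\]
and put $\Phi(y,N)=0$ otherwise. Note that $(y+\gamma(u),N)$ is integral if and only if $(y,N)$ is. Expand $\abs\Phi^2$, and apply Fact \ref{fact:uniform} to $T$ with the functions $f_i$, and to the weakly mixing transformation $T\times T$ with the functions $f_i\otimes\overline{f_i}$. We find that
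\[
\sup_{y,N}\ \EE_{u\in[U]}\abs{\Phi(y+\gamma(u),N)}^2\longrightarrow0\qquad(U\to\infty).
\]
For fixed $U$, the sets $Y_P$ are asymptotically invariant under the shifts $\gamma(u)$, $u\in[U]$. It follows that
\[
\sup_N\ \EE_{y\in Y_P}\abs{\Phi(y,N)}^2\longrightarrow0\qquad(P\to\infty).
\]
Finally, take a box $\fB$ containing the cube $[-1,1]^s$. By Cauchy--Schwarz and Lemma \ref{lem:L2}, the sum in the theorem is at most
\[
\sum_{y\in Y_P}\rho_\TT(y)\abs{\Phi(y,N)}\ll P^{s-d}\Big(\EE_{y\in Y_P}\abs{\Phi(y,N)}^2\Big)^{1/2}=o(P^{s-d}).\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:End}

The restriction $D<d$ in Theorem \ref{thm:main} and the value $t(r,1)=r+1$ in Theorem \ref{thm:multi} cannot be improved, however many variables are used. The second example below is the discrete version of one used in \cite{Bourgain} and \cite{DK}.

\begin{proposition}
Let $d,s\geq2$.
\begin{enumerate}
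\item For $p_1=x_1^d$ and $p_2=F_d-x_1^d$, there is $\cA\subset\ZZ$ of positive density such that $\cR(\cA)$ contains no infinite arithmetic progression.
\item For the pattern $n,\ n+x,\dots,n+(k-1)x$ with $k>d$, there is $\cA\subset\ZZ^s$ with the same two properties.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an irrational $\theta$. In (1), take $\cA=\{n:\norm{\theta n}<1/16\}$. If the pattern occurs in $\cA$, then $\norm{\theta p_i(x)}<1/8$ for $i=1,2$. Hence $\norm{\theta N}<1/4$ for all $N\in\cR(\cA)$.

In (2), take $\cA=\{n:\norm{\theta F_d(n)}<2^{-d-2}\}$. The identity
\[
\sum_{j=0}^d(-1)^{d-j}\binom dj F_d(n+jx)=d!\,F_d(x)
\]
shows that $\norm{d!\,\theta N}<1/4$ for all $N\in\cR(\cA)$.

By Weyl's equidistribution theorem, both sets have positive density, and neither inequality can hold along an infinite progression.
\end{proof}

The pair in (1) is $F_d$-admissible. For this pair, $\cR(\cA)$ is therefore cofinite for every weakly mixing set, while for a Bohr set it need not contain a progression.

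The proofs of Theorems \ref{thm:main} and \ref{thm:multi} use only three properties of $F_d$: its rank is large, it is positive somewhere on $(0,\infty)^s$, and its singular series is bounded away from zero. They apply unchanged to any form with these properties. What our methods do not reach is a fixed number of variables.

\begin{question}
Does Theorem \ref{thm:main}(c) hold with $s_0$ depending on $d$ alone?
\end{question}

\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{lem:Weyl}]
Work in coordinates in which $\fB$ is a product of intervals. For $h=(h_1,\dots,h_{d-1})$ and $j\in[s]$, let $\Psi_j(h)$ be the derivative of $\partial F/\partial x_j$ in the directions $h_1,\dots,h_{d-1}$. It is a multilinear form with integer coefficients.

The function $\Delta_{h_1}\cdots\Delta_{h_{d-1}}w$ vanishes unless all $h_i=O(P)$. It is supported on a box with sides $O(P)$, and there it is a constant of modulus one times $e(\pm\alpha\sum_jx_j\Psi_j(h))$. Hence
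\[
V_d(w)\ll\sum_{h=O(P)}\ \prod_{j=1}^s\min\big(P,\norm{\alpha\Psi_j(h)}^{-1}\big)^2 .
\]
Let $Z(A,B)$ be the number of $h$ with $\abs{h_i}_\infty\leq A$ for all $i$ and $\norm{\alpha\Psi_j(h)}\leq B$ for all $j$.

Fix $h_1,\dots,h_{d-2}$ and cut $\TT^s$ into cubes of side $1/\lceil P\rceil$. If two values of $h_{d-1}$ put $\alpha\Psi(h)$ in the same cube, then their difference satisfies $\norm{\alpha\Psi_j}\leq1/P$ for all $j$. The maxima of the product over the cubes add up to $O(P^{2s})$, because $\sum l^{-2}$ converges. Therefore
\[
V_d(w)\ll P^{2s}Z(CP,1/P)
\]
for some constant $C$. Davenport's shrinking lemma \cite[Lemma 12.6]{Davenport}, applied to each $h_i$ in turn as in \cite[\S2]{Birch}, gives
\[
Z(CP,1/P)\ll(P/Y)^{(d-1)s}\,Z(Y,Y^{d-1}P^{-d}),\qquad1\leq Y\leq P .
\]
Take $Y=cQ^{1/(d-1)}$, with $0<c\leq1$ so small that $\abs{\Psi_j(h)}\leq Q$ whenever all $\abs{h_i}_\infty\leq Y$. If $Y<1$, then $Q\ll1$ and the lemma is trivial.

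Suppose that some $h$ counted by $Z(Y,Y^{d-1}P^{-d})$ has $\Psi_j(h)\neq0$. Then $q=\abs{\Psi_j(h)}$ shows that $\alpha\in\fM(Q)$, contrary to the assumption. So every such $h$ lies on the variety $\Psi_1=\dots=\Psi_s=0$. This cone meets the diagonal $h_1=\dots=h_{d-1}$ in the set $\{\nabla F=0\}$, so its dimension is at most $(d-1)s-\rk F$. Consequently
\[
Z(Y,Y^{d-1}P^{-d})\ll Y^{(d-1)s-\rk F}.
\]
Combining the estimates, we obtain $V_d(w)\ll P^{(d+1)s}Y^{-\rk F}$, as claimed.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bergelson} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems}, 7:337--349, 1987.

\bibitem{BHMP} V.~Bergelson, B.~Host, R.~McCutcheon, and F.~Parreau. Aspects of uniformity in recurrence. \emph{Colloq. Math.}, 84/85:549--576, 2000.

\bibitem{BL} V.~Bergelson and A.~Leibman. Polynomial extensions of van der Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.}, 9:725--753, 1996.

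\bibitem{BLL} V.~Bergelson, A.~Leibman, and E.~Lesigne. Intersective polynomials and the polynomial Szemer\'edi theorem. \emph{Adv. Math.}, 219:369--388, 2008.

\bibitem{Birch} B.~J. Birch. Forms in many variables. \emph{Proc. Roy. Soc. London Ser. A}, 265:245--263, 1962.

\bibitem{Bourgain} J.~Bourgain. A Szemer\'edi type theorem for sets of positive density in $\RR^k$. \emph{Israel J. Math.}, 54:307--316, 1986.

\bibitem{BHB} T.~D. Browning and D.~R. Heath-Brown. Forms in many variables and differing degrees. \emph{J. Eur. Math. Soc.}, 19:357--394, 2017.

\bibitem{CM} B.~Cook and \'A.~Magyar. Diophantine equations in the primes. \emph{Invent. Math.}, 198:701--737, 2014.

\bibitem{CMP} B.~Cook, \'A.~Magyar, and M.~Pramanik. A Roth-type theorem for dense subsets of $\RR^d$. \emph{Bull. Lond. Math. Soc.}, 49:676--689, 2017.

\bibitem{Davenport} H.~Davenport. \emph{Analytic methods for Diophantine equations and Diophantine inequalities}. Cambridge University Press, second edition, 2005.

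\bibitem{DK} P.~Durcik and V.~Kova\v{c}. A Szemer\'edi-type theorem for subsets of the unit cube. \emph{Anal. PDE}, 15:507--549, 2022.

\bibitem{DKR} P.~Durcik, V.~Kova\v{c}, and L.~Rimani\'c. On side lengths of corners in positive density subsets of the Euclidean space. \emph{Int. Math. Res. Not.}, (22):6844--6869, 2018.

\bibitem{Fish} A.~Fish. Solvability of linear equations within weak mixing sets. \emph{Israel J. Math.}, 184:477--504, 2011.

\bibitem{FHK} N.~Frantzikinakis, B.~Host, and B.~Kra. The polynomial multidimensional Szemer\'edi theorem along shifted primes. \emph{Israel J. Math.}, 194:331--348, 2013.

\bibitem{Kifer} Y.~Kifer. Ergodic theorems for nonconventional arrays and an extension of the Szemer\'edi theorem. \emph{Discrete Contin. Dyn. Syst.}, 38:2687--2716, 2018.

\bibitem{Konieczny} J.~Konieczny. Weakly mixing sets of integers and polynomial equations. arXiv preprint, 2016.

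\bibitem{Leibman} A.~Leibman. Multiple recurrence theorem for measure preserving actions of a nilpotent group. \emph{Geom. Funct. Anal.}, 8:853--931, 1998.

\bibitem{MKS} W.~Magnus, A.~Karrass, and D.~Solitar. \emph{Combinatorial group theory}. Interscience, 1966.

\bibitem{Magyar02} \'A.~Magyar. Diophantine equations and ergodic theorems. \emph{Amer. J. Math.}, 124:921--953, 2002.

\bibitem{Magyar08} \'A.~Magyar. On distance sets of large sets of integer points. \emph{Israel J. Math.}, 164:251--263, 2008.

\bibitem{Schmidt} W.~M. Schmidt. The density of integer points on homogeneous varieties. \emph{Acta Math.}, 154:243--296, 1985.

\bibitem{Varnavides} P.~Varnavides. On certain sets of positive density. \emph{J. London Math. Soc.}, 34:358--360, 1959.

\bibitem{Walsh} M.~N. Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.}, 175:1667--1688, 2012.

\bibitem{ZK} P.~Zorin-Kranich. Norm convergence of multiple ergodic averages on amenable groups. \emph{J. Anal. Math.}, 130:219--241, 2016.

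\end{thebibliography}

\end{document}
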